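\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\ud}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathscr X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Transport noise prevents collapse]{Smooth transport noise prevents collapse in\\ Vlasov--Poisson equations}
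\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q83, 60H15, 60H50, 35B44, 35B40}
\keywords{Stochastic Vlasov--Poisson equation, transport noise, regularization by noise, gravitational collapse, Landau damping}

\begin{abstract}
We prove that finitely many smooth, time-independent modes of transport noise prevent blow-up in the Vlasov--Poisson equation on the torus, in every dimension $d\ge3$ and for both signs of the interaction. Given a bound on the initial density, we choose an explicit trigonometric noise for which, with probability as close to one as desired, the solution is smooth for all times, its force field decays algebraically, and its velocity distribution approaches a spreading Maxwellian. The equation has no dissipation, and the data need not be small, symmetric, or close to an equilibrium. For the gravitational interaction and $d\ge4$, we construct admissible data that collapse in finite time when the noise is absent.
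\end{abstract}

\maketitle

\section{Introduction}

A collisionless system of charges or of gravitating masses is often exposed to external forces that fluctuate much faster than the system evolves. Its distribution function then obeys the stochastic Vlasov equation with transport noise (see, e.g., \cite{BP22,CSZZ25,FL25,Nas24})
\begin{equation}\label{eq:Vla}
\ud_tf+\left(v\cdot\nabla_xf+E(t,x)\cdot\nabla_vf\right)\ud t+\sum_{k=1}^K\sigma_k(x)\cdot\nabla_vf\odot\ud\beta_k(t)=0,
\end{equation}
for $t\ge0$, $x\in\T^d$ and $v\in\R^d$. The $\beta_k$ are independent Brownian motions and $\odot$ indicates Stratonovich integration. The force is coupled to $f$ by
\begin{equation}\label{eq:Poi}
E=-\nabla u,\qquad-\Delta u=\lambda(\rho_f-1),\qquad\rho_f=\int_{\R^d}f\,\ud v,
\end{equation}
where $\lambda>0$ describes a plasma and $\lambda<0$ a gravitating system.

Without noise, smooth solutions are global for $d\le3$ \cite{BR91,LP91,Pfa92}, and global existence in the repulsive case on $\R^4$ was obtained recently \cite{Kat26}. Gravitating systems can collapse when $d\ge4$ \cite{Hor82}. Decay of the field, or Landau damping, is known for small and very smooth perturbations of stable equilibria \cite{MV11}, and it fails for general data \cite{LZ11}.

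With noise, Delarue, Flandoli and Vincenzi \cite{DFV14} showed that finitely many point charges on the line do not collapse. This regularizing effect is one of the motivations of the numerical work of Cui, Sheng, Zhang and Zhou \cite{CSZZ25}, where the existence of a solution to \eqref{eq:Vla}--\eqref{eq:Poi} is a hypothesis (see also \cite{BC24}). Bedrossian and Papathanasiou \cite{BP22} constructed local strong solutions for $d\le3$. Flandoli and Luo \cite{FL25} constructed weak solutions for $d=3$ and showed that they approximate a Vlasov equation with velocity diffusion when the correlation length of the noise tends to zero. These works leave open whether noise can stop the collapse of a smooth density.

For other equations, the scaling limit of Galeati \cite{Gal20} has been used to delay or prevent blow-up \cite{Agr26,FGL21,FL21}. Those equations are dissipative, and the noise enhances a viscosity that is already present. Results for the Euler equations use other perturbations, such as superlinear noise \cite{Bag23} or pseudo-transport noise \cite{JR26}. We know of no earlier result in which noise prevents the blow-up of smooth solutions to a Vlasov equation.

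A global result for \eqref{eq:Vla}--\eqref{eq:Poi} meets three obstacles. First, the characteristics
\begin{equation}\label{eq:SDE}
\ud X_t=V_t\,\ud t,\qquad\ud V_t=E(t,X_t)\,\ud t+\sum_{k=1}^K\sigma_k(X_t)\,\ud\beta_k(t)
\end{equation}
preserve volume, so no $L^q$ norm of $f$ decays. The scaling limit controls a bounded time interval, and there is no viscous small-data theory to take over afterwards. Second, the noise heats the system indefinitely. The velocity support spreads, and the resulting a priori bound on $\rho_f$ grows polynomially in time. Third, mixing by a smooth random flow is stable under small Lipschitz perturbations, but $E$ is not known to be uniformly Lipschitz, and it depends on the noise.

Our argument uses a functional equivalent to the squared $H^{-1/6}$ norm on phase space. It is dissipated along the nonlinear flow, up to an error that measures how far $E$ is from having a small Lipschitz constant. By removing low frequencies repeatedly, we split the solution into a part whose spatial density is nearly constant and a remainder that is very small in $H^{-1/6}$. The field of the remainder contributes to the error \emph{superlinearly}, and this gain absorbs all polynomial losses due to heating.

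The outcome is Theorem \ref{thm:main}. For any $d\ge3$, either sign of $\lambda$, and any bounded class of smooth data, one fixed noise with finitely many Fourier modes makes the solution globally smooth with probability close to one. On the same event $E(t)$ decays algebraically and the velocity distribution becomes Maxwellian. The last two conclusions are a form of large-data Landau damping, and they include the physical dimension $d=3$.

Several tools are borrowed. The initial time interval is handled by the scaling limit of \cite{FL25,Gal20}. Negative Sobolev norms and Fourier second moments for transport noise appear in \cite{CDG24,LTZ24}, and for the linear kinetic model in \cite{Nas24}. Our weight contains a mixed term as in hypocoercivity \cite{Vil09}. We also use a velocity averaging multiplier in the spirit of \cite{JLT22} and Fourier splitting \cite{Sch85}.

Section \ref{S2} fixes the noise and collects the evolution laws that we need. The mixing functional is constructed in section \ref{S3}, and the main theorem is stated and proved in section \ref{S4}. Section \ref{S5} gives data that collapse without noise.

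\section{Preliminaries}\label{S2}

Let $d\ge3$ and $\lambda\ne0$. We give $\T^d=(\R/2\pi\Z)^d$ its normalized measure and put $\X=\T^d\times\R^d$ and $\la v\ra=(1+|v|^2)^{1/2}$. The $L^q$ norm is $\|\cdot\|_q$. We write $\bar h=\int h\,\ud x$, $\tilde h=h-\bar h$, and
\[
\hat h(\xi,\eta)=\int_\X e^{-\mathrm i\xi\cdot x-\mathrm i\eta\cdot v}h\,\ud x\ud v,\qquad\zeta=(\xi,\eta)\in\Z^d\times\R^d,\qquad\int\ud\zeta=(2\pi)^{-d}\sum_\xi\int\ud\eta .
\]
The multiplier with symbol $\psi$ is $\psi(D)$. The field generated through \eqref{eq:Poi} by a density $\varrho$ is $\mathsf E[\varrho]=-\lambda\nabla(-\Delta)^{-1}\tilde\varrho$. Fix a radial $\chi\in C_c^\infty(B(0,2);[0,1])$ equal to one on $B(0,1)$, and set
\[
\rho_R[h]=\int\chi(v/R)h\,\ud v,\qquad\|h\|_Y=\int\|h(\cdot,v)\|_{C^{1/2}(\T^d)}\ud v,\qquad s=\frac16,\quad p=12d,\quad a=\frac1{6d}.
\]

\begin{hypothesis}\label{hyp}
The initial value $f_0\in C_c^\infty(\X)$ is a non-random probability density. For a given $M\ge1$, it is supported in $\{|v|\le M\}$ and satisfies $\|f_0\|_\infty\le M$ and $\|f_0\|_Y\le M$.
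\end{hypothesis}

The noise has two parameters, an intensity $\kappa>0$ and an odd integer $n$. Let $P$ be the transition operator of the simple random walk on $\Z^d$, and let $\pi_n$ be its law after $n$ steps from the origin. Then $\pi_n(0)=0$, and $\max\pi_n\to0$ as $n\to\infty$. The $\sigma_k$ are the finitely many vector fields
\begin{equation}\label{eq:noise}
\sqrt{2\kappa\pi_n(\ell)}\cos(\ell\cdot x)\,\mathbf e_i,\qquad\sqrt{2\kappa\pi_n(\ell)}\sin(\ell\cdot x)\,\mathbf e_i,\qquad\ell\in\operatorname{supp}\pi_n,\quad1\le i\le d.
\end{equation}
Their covariance is $\sum_k\sigma_k(x)\otimes\sigma_k(y)=2\kappa\big(d^{-1}\sum_i\cos(x_i-y_i)\big)^nI$.

\begin{lemma}\label{lem:local}
Under Hypothesis \ref{hyp}, equations \eqref{eq:Vla}--\eqref{eq:Poi} have a unique maximal adapted solution on $[0,T_*)$, with $f_t\in C_c^\infty(\X)$. It is transported by the volume-preserving flow $\Phi_{r,t}$ of \eqref{eq:SDE}. If $T_*<\infty$, then $\sup_{t<T_*}\|E(t)\|_\infty=\infty$.
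\end{lemma}

\begin{proof}
Let $W(t,x)=\sum_k\sigma_k(x)\beta_k(t)$. In the variable $V'=V-W(t,X)$, the system \eqref{eq:SDE} becomes
\[
\dot X=V'+W,\qquad\dot V'=E-((V'+W)\cdot\nabla)W .
\]
The substitution preserves volume and leaves $\rho_f$ unchanged. The new vector field is divergence free. Apart from $E$, it is continuous in time, smooth in space, and of linear growth. Hence the classical iteration \cite[Theorem 1.1]{Rei07} applies path by path. That proof needs only volume preservation, Gronwall's inequality, and the bounds
\[
\|E\|_\infty\le C\|\rho_f\|_\infty,\qquad\|\nabla E\|_\infty\le C(1+\|\rho_f\|_\infty)(1+\log_+\|\nabla\rho_f\|_\infty),
\]
which hold on $\T^d$ for every $d$. It gives a unique $C^1$ solution that continues as long as its velocity support is bounded. By Gronwall's inequality, this is the case while $E$ is bounded. Higher regularity follows inductively from Schauder estimates, and the solution is adapted because the iterates are.
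\end{proof}

The substitution $t'=\kappa^{1/3}t$, $v'=\kappa^{-1/3}v$, $f'=\kappa^{d/3}f$ replaces $(\kappa,\lambda)$ by $(1,\lambda\kappa^{-2/3})$ and preserves $\|f_0\|_Y$. In the proofs we therefore take
\begin{equation}\label{eq:scaled}
\kappa=1,\qquad|\lambda|\,\|f_0\|_Y\le c_d,
\end{equation}
where $c_d\in(0,1]$ will be chosen small in terms of $d$. In particular $|\lambda|\le1$. Constants implied by $\lesssim$ may depend on $d$ and on the original $\lambda,\kappa,M$, but \emph{never on $n$}. In section \ref{S3} they depend only on $d$.

Write $S_{r,t}g=g\circ\Phi_{r,t}^{-1}$. This is an isometry of every $L^q(\X)$. If $g\in C_c^\infty(\X)$ is measurable with respect to the noise up to time $r$, we call $h_t=S_{r,t}g$ a \emph{transported function}. It solves the It\^o equation
\begin{equation}\label{eq:Ito}
\ud h=(\cL h-E\cdot\nabla_vh)\,\ud t-\sum_k\sigma_k\cdot\nabla_vh\,\ud\beta_k,\qquad\cL=-v\cdot\nabla_x+\Delta_v .
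\end{equation}
From \eqref{eq:noise} we obtain, for $y\in\R^d$,
\begin{equation}\label{eq:jump}
\sum_k|y\cdot\widehat{\sigma_kh}(\xi,\eta)|^2=2|y|^2\sum_\ell\pi_n(\ell)|\hat h(\xi-\ell,\eta)|^2 .
\end{equation}

Let $\tau\le T_*$ be a stopping time before which $\|E\|_\infty\le1$; it is specified in section \ref{S4}. \emph{Throughout, time-dependent quantities inside expectations, suprema and time integrals are set to zero for $t\ge\tau$.} The symbol $\ud\mathcal M$ denotes the differential of a continuous local martingale. If $\mathcal Y,F,G\ge0$ and $\ud\mathcal Y\le(F-G)\ud t+\ud\mathcal M$ on $[r,r']\cap[0,\tau)$, then localization and Fatou's lemma give, for every $y>0$,
\begin{equation}\label{eq:max}
\max\Big\{\E\mathcal Y_{r'}+\E\int_r^{r'}G\,\ud t,\ \ y\,\PP\Big(\sup_{[r,r']}\mathcal Y>y\Big)\Big\}\le\E\mathcal Y_r+\E\int_r^{r'}F\,\ud t .
\end{equation}

\begin{proposition}\label{prop:mom}
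For a transported function $h$ and $\mu\ge0$,
\begin{equation}\label{eq:mom}
\E\sup_{r\le t\le r'}\int\la v\ra^\mu|h_t|\lesssim_\mu\E\int(\la v\ra+r'-r)^\mu|h_r| .
\end{equation}
Moreover, for $t\ge1$ and $y>0$,
\begin{equation}\label{eq:energy}
\PP\Big(\sup_{r\le t}\int|v|^2f_r>y\Big)\lesssim t/y .
\end{equation}
\end{proposition}

\begin{proof}
Along each characteristic, the martingale part of $V_t$ has bracket $2(t-r)I$ and the drift is bounded by one. Thus \eqref{eq:mom} follows from the Burkholder--Davis--Gundy inequality and volume preservation. As in \cite[Proposition 2.3]{CSZZ25}, the continuity equation and It\^o's formula show that
\[
\mathcal H=\frac12\int|v|^2f+\frac1{2\lambda}\|E\|_2^2\qquad\text{satisfies}\qquad\ud\mathcal H=d\,\ud t+\ud\mathcal M .
\]
Apply \eqref{eq:max} to $\mathcal H+(2|\lambda|)^{-1}\ge\frac12\int|v|^2f$.
\end{proof}

We record four elementary inequalities. Splitting the velocity integral at the optimal radius gives, for $q\ge1$,
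\begin{equation}\label{eq:dens}
\Big\|\int|h|\,\ud v\Big\|_q^q\lesssim_q\|h\|_\infty^{q-1}\int|v|^{d(q-1)}|h|,\qquad\Big\|\int_{|v|\ge R}f\,\ud v\Big\|_2^2\lesssim R^{-\mu}\int\la v\ra^{\mu+d}f .
\end{equation}
By duality, and by interpolation from $W^{1,p}\subset C^{11/12}$, there is $\vartheta=\vartheta(d)>0$ such that, for $R\ge1$,
\begin{equation}\label{eq:trace}
\|\rho_R[h]\|_{H^{-1}}\lesssim R^{d/2}\|h\|_{H^{-s}},\qquad\|E\|_{C^{1/2}}\lesssim\|E\|_2^{\vartheta}\|E\|_{W^{1,p}}^{1-\vartheta}.
\end{equation}

\section{A mixing functional for the nonlinear flow}\label{S3}

We construct a weight adapted to the noise in subsection \ref{S3.1} and estimate the effect of the field in subsection \ref{S3.2}. Velocity averaging is added in subsection \ref{S3.3}. All three steps start from the same identity. If $\psi$ is a bounded, real, even symbol with a bounded $\eta$-gradient, then \eqref{eq:Ito} and \eqref{eq:jump} yield
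\begin{gather}\label{eq:Itopsi}
\ud\int\psi|\hat h|^2\ud\zeta=\Big(\int(\mathcal A\psi)|\hat h|^2\ud\zeta-2\la E\cdot\nabla_vh,\psi(D)h\ra\Big)\ud t+\ud\mathcal M,\\
\mathcal A\psi=-\xi\cdot\nabla_\eta\psi+2|\eta|^2(P^n\psi-\psi),\notag
\end{gather}
where $P$ acts on the variable $\xi$.

\subsection{A superharmonic weight}\label{S3.1}
For a constant $A\ge1$, set
\[
Q(\xi,\eta)=A+|\xi-\eta/4|^2+|\eta|^2/16,\qquad w=Q^{-s}.
\]

\begin{lemma}\label{lem:weight}
If $A=A(d)$ is large enough, then for every $n\ge1$,
\[
P^nw\le w,\qquad\mathcal Aw\le-\frac s8Q^{-s-1}|\zeta|^2 .
\]
\end{lemma}

\begin{proof}
Since $|\nabla_\xi Q|^2\le4Q$ and $d\ge3$,
\[
\frac1{2d}\Delta_\xi w\le-sQ^{-s-1}\Big(1-\frac{2(s+1)}d\Big)\le-\frac{2s}9Q^{-s-1}.
\]
Taylor's formula gives $Pw-w=\frac1{2d}\Delta_\xi w+O(Q^{-s-2})$, uniformly in $A\ge1$. Hence $Pw-w\le-\frac s8Q^{-s-1}$ for large $A$. As $P$ preserves order, $P^nw\le Pw\le w$. Finally $\nabla_\eta Q=-\xi/2+\eta/4$, so
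\[
\mathcal Aw\le sQ^{-s-1}\Big(-\frac{|\xi|^2}2+\frac{\xi\cdot\eta}4-\frac{|\eta|^2}4\Big)\le-\frac s8Q^{-s-1}|\zeta|^2 .\qedhere
\]
\end{proof}

Fix such an $A$ and define
\[
\cN(h)=\int w|\hat h|^2\ud\zeta\asymp\|h\|_{H^{-s}}^2,\qquad\cD(h)=\int w\min(1,|\zeta|^2)|\hat h|^2\ud\zeta .
\]
The dissipation $\cD$ controls all modes except those with $\xi=0$ and small $\eta$.

\subsection{The effect of the field}\label{S3.2}
Write $\delta_yg=g(\cdot+y)-g$ and $p'=p/(p-1)$. For $\theta\in(0,1]$, the \emph{excess} of a field over the Lipschitz constant $\theta$ is
\[
\Theta(E)=\int_{\R^d}|y|^{2s-d-1}\big\|(|\delta_yE|-\theta|y|)_+\big\|_{p'}\,\ud y .
\]
We also use the norm $\|h\|_*=\|h\|_{L^{2p}_xL^2_v}$.

\begin{lemma}\label{lem:comm}
Let $E$ be smooth with mean zero and $\|E\|_{C^{1/2}}\le\theta$. For $h\in C_c^\infty(\X)$,
\[
|\la E\cdot\nabla_vh,w(D)h\ra|\lesssim\theta\cD(h)+\Theta(E)\|h\|_*^2 .
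\]
\end{lemma}

\begin{proof}
Write $h=h_0+h_1$, where $h_0$ contains the modes $\xi=0$, $|\eta|\le1$. Then
\[
\|\nabla_vh_0\|_2^2+\cN(h_1)\lesssim\cD(h),\qquad\|h_1\|_*\le2\|h\|_* .
\]
The term containing $h_0$ twice vanishes because $\bar E=0$. In each mixed term we move $\nabla_v$ onto $h_0$ and obtain the bound $C\|E\|_{H^s}\|\nabla_vh_0\|_2\|h_1\|_{H^{-s}}\lesssim\theta\cD(h)$.

For the remaining term, put $g=w(D)h_1$ and $\mathbf E=(0,E)$, a divergence-free field on $\X$. We must estimate $\la Q(D)^sg,\mathbf E\cdot\nabla g\ra$. Let $\Gamma_r$ be the Gaussian density on $\R^{2d}$ with Fourier transform $e^{-r(Q-A)}$. Subordination gives positive constants $c,c'$ such that
\[
Q^s-A^s=\int(1-\cos\zeta\cdot y)J(y)\,\ud y,\qquad J=c\int_0^\infty e^{-Ar}\Gamma_r\frac{\ud r}{r^{1+s}},\qquad g=c'\int_0^\infty e^{-Ar}\Gamma_r*h_1\frac{\ud r}{r^{1-s}}.
\]
In particular $|\nabla J(y)|\lesssim|y|^{-2d-2s-1}$. With $z\in\X$ and $y\in\R^{2d}$, we have
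\[
\delta_yg\;\delta_y(\mathbf E\cdot\nabla g)=\tfrac12\big(\mathbf E(z)\cdot\nabla_z+\delta_y\mathbf E(z)\cdot\nabla_y\big)(\delta_yg)^2 .
\]
Since $\la g,\mathbf E\cdot\nabla g\ra=0$, integration by parts in $z$ and $y$ yields
\[
\la Q(D)^sg,\mathbf E\cdot\nabla g\ra=\frac12\iint J\,\delta_yg\;\delta_y(\mathbf E\cdot\nabla g)\,\ud z\ud y=-\frac14\iint(\delta_yg)^2\,\delta_y\mathbf E\cdot\nabla J(y)\,\ud z\ud y .
\]
Write $y=(y_x,y_v)$ and use $|\delta_y\mathbf E|\le\theta|y|+(|\delta_{y_x}E|-\theta|y_x|)_+$. The first summand contributes at most $C\theta\|g\|_{H^s}^2\lesssim\theta\cN(h_1)$. For the second, $\|\delta_y\Gamma_r\|_1\lesssim\min(1,|y|r^{-1/2})$ implies $\|\delta_yg\|_*\lesssim|y|^{2s}\|h\|_*$. By H\"older's inequality in $x$, its contribution is at most
\[
C\|h\|_*^2\int_{\R^{2d}}|y|^{2s-2d-1}\big\|(|\delta_{y_x}E|-\theta|y_x|)_+\big\|_{p'}\ud y .
\]
Integration in $y_v$ completes the proof.
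\end{proof}

The exponent $2+a>2$ in the next lemma is the superlinear gain mentioned in the introduction.

\begin{lemma}\label{lem:excess}
If $E=E_1+E_2$ and $q\ge2$, then
\[
\Theta(E)\lesssim_{q,\theta}\|\nabla E_1\|_{2q}^q+\|E_2\|_2^a\|\nabla E_2\|_2^2 .
\]
The first term may be omitted if $E_1$ has Lipschitz constant at most $\theta/2$.
\end{lemma}

\begin{proof}
We have $(|\delta_yE|-\theta|y|)_+\le\sum_{i=1}^2(|\delta_yE_i|-\theta|y|/2)_+$, and $(b-b')_+\le b^q(b')^{1-q}$ for $b\ge0$, $b'>0$. The $L^{p'}$ norm of the first summand is thus at most $C|y|^{1-q}\min(1,|y|)^q\|\nabla E_1\|_{2q}^q$. This is integrable against $|y|^{2s-d-1}$.

For the second summand, use the exponent $2+a$ in place of $q$. Since $d(a/2+1/p)=1/6$, the Gagliardo--Nirenberg inequality gives
\[
\|\delta_yE_2\|_{(2+a)p'}^{2+a}\lesssim\|\delta_yE_2\|_2^{a+11/6}\|\nabla E_2\|_2^{1/6}\lesssim\min(1,|y|)^{11/6}\|E_2\|_2^a\|\nabla E_2\|_2^2 .
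\]
The function $|y|^{2s-d-2-a}\min(1,|y|)^{11/6}$ is integrable on $\R^d$ because $a<1/6$.
\end{proof}

\subsection{Dissipation and velocity averaging}\label{S3.3}

\begin{proposition}\label{prop:Lyap}
Let $\theta$ be small enough in terms of $d$. For each $R\ge1$ there is a quadratic functional $\cN_R\asymp\cN$ such that every transported function satisfies
\begin{equation}\label{eq:Lyap}
\ud\cN_R(h)\le-c\big(\cD(h)+R^{1-d}\|\tilde\rho_R[h]\|_2^2\big)\ud t+C\Theta(E)\|h\|_*^2\,\ud t+\ud\mathcal M
\end{equation}
as long as $\|E\|_{C^{1/2}}\le\theta$. All constants depend only on $d$.
\end{proposition}

\begin{proof}
By \eqref{eq:Itopsi} and Lemmas \ref{lem:weight} and \ref{lem:comm}, for small $\theta$,
\begin{equation}\label{eq:Lyap0}
\ud\cN(h)\le-c\cD(h)\,\ud t+C\Theta(E)\|h\|_*^2\,\ud t+\ud\mathcal M .
\end{equation}
Set $\psi(0,\eta)=0$, and for $\xi\ne0$ let
\[
\psi(\xi,\eta)=\frac{\xi\cdot\eta}{|\xi|^2(R^{-2}+|\eta|^2)^{1/2}}\,\chi\big(\eta/|\xi|^{1/3}\big),\qquad\omega(\xi,\eta)=R\la R\eta\ra^{-3}\mathbf 1_{\{\xi\ne0,\ |\eta|\le|\xi|^{1/3}\}}.
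\]
On the support of $\psi$ we have $w\asymp|\xi|^{-1/3}$. Therefore
\[
\la\eta\ra^2|\psi|\lesssim w\mathbf 1_{\xi\ne0},\qquad\xi\cdot\nabla_\eta\psi\ge\omega-Cw\mathbf 1_{\xi\ne0}.
\]
As $P^nw\le w$, it follows that $\mathcal A\psi\le-\omega+Cw\min(1,|\zeta|^2)$.

The multiplier $b(D)$ with symbol $|\eta|/\la\eta\ra$ commutes with $E$, and multiplication by a $C^{1/2}$ function is bounded on $H^{-s}$. Hence
\[
|\la E\cdot\nabla_vh,\psi(D)h\ra|\lesssim\|E\,b(D)h\|_{H^{-s}}\|\tilde h\|_{H^{-s}}\lesssim\cD(h).
\]
So the drift of $\int\psi|\hat h|^2\ud\zeta$ is at most $-\int\omega|\hat h|^2\ud\zeta+C\cD(h)$.

The $\xi$th Fourier coefficient of $\rho_R[h]$ is $(2\pi)^{-d}\int R^d\hat\chi(R\eta)\hat h(\xi,\eta)\,\ud\eta$. For $\xi\neq0$, apply the Cauchy--Schwarz inequality with the weight $\omega$ on $|\eta|\le|\xi|^{1/3}$ and with the weight $w\gtrsim|\eta|^{-1}$ elsewhere. This gives
\[
\|\tilde\rho_R[h]\|_2^2\lesssim R^{d-1}\Big(\int\omega|\hat h|^2\ud\zeta+\cD(h)\Big).
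\]
In view of \eqref{eq:Lyap0}, we may take $\cN_R(h)=C_1\cN(h)+\int\psi|\hat h|^2\ud\zeta$ with $C_1=C_1(d)$ large.
\end{proof}

\section{Global regularity and damping}\label{S4}

We state the main result in the original variables.

\begin{theorem}\label{thm:main}
For every $d\ge3$ there are $C_d,\gamma>0$ with the following property. Let $\lambda\ne0$, $M\ge1$, $\varepsilon\in(0,1)$ and
\[
\kappa\ge C_d(|\lambda|M)^{3/2}.
\]
Then there are $n_0$ and $C$ such that, for every odd $n\ge n_0$ and every $f_0$ satisfying Hypothesis \ref{hyp}, the solution of \eqref{eq:Vla}--\eqref{eq:Poi} with the noise \eqref{eq:noise} has the following properties with probability at least $1-\varepsilon$.
\begin{enumerate}
\item[(i)] It is global: $T_*=\infty$ and $f_t\in C_c^\infty(\X)$ for all $t\ge0$.
\item[(ii)] Its field satisfies $\|E(t)\|_{C^{1/2}}\le C(1+t)^{-\gamma}$ for all $t\ge0$.
\item[(iii)] As $t\to\infty$, the probability measures $(2\kappa t)^{d/2}\bar f(t,\sqrt{2\kappa t}\,v)\,\ud v$ converge weakly to the standard Gaussian measure on $\R^d$.
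\end{enumerate}
\end{theorem}

We return to the normalization \eqref{eq:scaled}. Fix $\theta=\theta(d)$ small enough for Proposition \ref{prop:Lyap} and for the contraction in subsection \ref{S4.1}. Since $a,\vartheta>0$, we can fix $B=B(d)$ so large that
\begin{equation}\label{eq:B}
B':=B-3d-2\quad\text{satisfies}\quad(1+a/2)B'\ge B+3,\qquad\vartheta B'/2\ge d+1 .
\end{equation}
Write $\Theta_t=\Theta(E(t))$ and define
\[
\tau=T_*\wedge\inf\Big\{t<T_*:\ \|E(t)\|_{C^{1/2}}\ge\theta\ \text{ or }\ \int_0^t(1+r)^B\Theta_r\,\ud r\ge1\Big\}.
\]
By Lemma \ref{lem:local}, if $\tau$ is finite then $\tau<T_*$, and one of the two thresholds is attained at $\tau$. We shall show that this is unlikely.

\subsection{Bounded time intervals}\label{S4.1}

\begin{proposition}\label{prop:init}
Let $c_d$ in \eqref{eq:scaled} be small enough. For every $\Lambda_0\ge1$, the probability that
\[
\tau>\Lambda_0\quad\text{and}\quad\int_0^{\Lambda_0}(1+t)^B\Theta_t\,\ud t\le\frac12
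\]
tends to one as $n\to\infty$, uniformly in $f_0$.
\end{proposition}

\begin{proof}
Let $k_t$ and $k_t^{\T}$ be the heat kernels of $\R^d$ and $\T^d$. By the Fourier transform, $e^{t\cL}F$ is the convolution of $F(x-tv,v)$ with the kernel
\[
k_t(v)\,k^{\T}_{t^3/12}(x-tv/2).
\]
On a function with zero $x$-average, $k^{\T}$ may be replaced by $k^{\T}-1$. The derivative $\nabla_v+t\nabla_x$ of the resulting kernel has $L^1$ norm $\lesssim t^{-1/2}e^{-t}$. The shear $(x,v)\mapsto(x-tv,v)$ acts isometrically on $Y$, and with norm $\lesssim(1+t)^s$ on $H^{-s}$. Thus $e^{t\cL}$ is a contraction on $Y$, and
\[
\|e^{t\cL}\dv_v\tilde F\|_{\mathfrak B}\le C(d)\,t^{-1/2}e^{-t/2}\|F\|_{\mathfrak B},\qquad\mathfrak B\in\{Y,H^{-s}\}.
\]
We work on the interval $I=[0,\Lambda_0]\cap[0,\tau)$. For small $\theta=\theta(d)$, the operator
\[
(\mathcal VF)_t=-\int_0^te^{(t-r)\cL}\dv_v\widetilde{(EF)}_r\,\ud r
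\]
has norm at most $1/2$ on $L^\infty(I;\mathfrak B)$ for both choices of $\mathfrak B$. The mild form of \eqref{eq:Ito} gives
\[
f=\bar f+e^{t\cL}\tilde f_0+\mathcal Vf+\tilde Z,\qquad Z_t=-\sum_k\int_0^te^{(t-r)\cL}\dv_v(\sigma_kf_r)\,\ud\beta_k(r).
\]
Since $\|\bar f\|_Y=1\le\|f_0\|_Y$, inversion of $1-\mathcal V$ yields $f=g+h$ with
\begin{equation}\label{eq:gh}
\sup_I\|g\|_Y\le6\|f_0\|_Y,\qquad\sup_I\|h\|_{H^{-s}}\le2\sup_I\|Z\|_{H^{-s}}.
\end{equation}

We claim that $\sup_I\|Z\|_{H^{-s}}\to0$ in probability. We have
\[
Z_t=f_t-e^{t\cL}f_0+\int_0^te^{(t-r)\cL}\dv_v(Ef)\,\ud r,\qquad\|e^{t\cL}\dv_v\|_{L^2\to L^2}\lesssim t^{-1/2}.
\]
So $\sup_I\|Z\|_2\le C(\Lambda_0)$, and the modes $|\zeta|>N$ of $Z$ have $H^{-s}$ norm at most $C(\Lambda_0)N^{-s}$. For fixed $(\xi,\eta)$, the process
\[
\exp\Big(\int_0^t|\eta-r\xi|^2\ud r\Big)\hat Z_t(\xi,\eta-t\xi),
\]
stopped at $\tau$, is a martingale. Apply Doob's inequality and \eqref{eq:jump}, and integrate over $|\xi|\le N$ and $|\eta|\le N(1+\Lambda_0)$. This gives
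\[
\E\sup_I\int_{|\zeta|\le N}|\hat Z_t|^2\ud\zeta\le C(N,\Lambda_0)\|f_0\|_2^2\max\pi_n,
\]
and the claim follows.

Put $E_1=\mathsf E[\rho_R[g]]$ and $E_2=E-E_1$. By \eqref{eq:gh}, \eqref{eq:scaled} and Schauder's estimate, the $C^{1/2}$ norm and the Lipschitz constant of $E_1$ are at most $\theta/4$ if $c_d$ is small. The same holds for $E(0)$, so $\tau>0$. The field $E_2$ is generated by $\rho_R[h]+\int(1-\chi(v/R))f\,\ud v$. Taking first $R$ and then $n$ large, we see from \eqref{eq:mom}, \eqref{eq:dens} and \eqref{eq:trace} that $\sup_I\|E_2\|_2$ is arbitrarily small in probability. Also $\sup_I\|E_2\|_{W^{1,p}}\lesssim1+\sup_I\|\rho_f\|_p$ is bounded in probability, uniformly in $R$ and $n$.

By \eqref{eq:trace} and Lemma \ref{lem:excess}, with probability tending to one we have $\|E\|_{C^{1/2}}\le\theta/2$ on $I$ and $\int_I(1+t)^B\Theta_t\,\ud t\le1/2$. On this event $\tau>\Lambda_0$, by continuity.
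\end{proof}

\subsection{Large times}\label{S4.2}
Let $\Lambda$ be a large power of two, and set
\[
\alpha=\frac1{20d^2},\quad\nu=\frac\alpha{2d},\quad\delta=\frac\nu{8d},\qquad L=\Lambda^\alpha,\quad T=L^2\Lambda^\delta,\quad\Xi=L\Lambda^{2\delta}.
\]
Here $L$ is a velocity scale, $T$ is slightly longer than the time needed to diffuse across it, and $\Xi$ will bound the displacement in velocity during such a time. Choose a smooth, even probability density $\varphi$ supported in the unit ball of $\R^d$, and define
\[
\Pi h=L^{-d}\varphi(\cdot/L)*\bar h,\qquad G_t=e^{(t-\Lambda/2)\Delta_v}\Pi f_{\Lambda/2}.
\]
The operator $\Pi$ preserves $C_c^\infty(\X)$ and is a contraction on every $L^q$. Its symbol is $\mathbf 1_{\xi=0}\hat\varphi(L\eta)$, so
\begin{equation}\label{eq:gap}
\cN(h-\Pi h)\lesssim L^2\cD(h).
\end{equation}

\begin{proposition}\label{prop:block}
Let $\Lambda$ exceed a threshold independent of $n$. Outside an event of probability at most $\Lambda^{-\nu/2}$,
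\begin{gather}
\sup_{\Lambda/2\le t\le2\Lambda}\|\Pi f_t-G_t\|_1\lesssim\Lambda^{-\nu},\label{eq:slow}\\
\sup_{\Lambda\le t\le2\Lambda}\|E(t)\|_{C^{1/2}}\le\Lambda^{-\nu/5},\qquad\int_\Lambda^{2\Lambda}\Theta_t\,\ud t\le\Lambda^{-B-1}.\label{eq:improve}
\end{gather}
\end{proposition}

\begin{proof}
Suppose that a transported function on a subinterval of $[\Lambda/4,2\Lambda]$ satisfies
\begin{equation}\label{eq:tame}
\|h\|_1+\|h\|_\infty\lesssim1,\qquad\E\sup_t\int\la v\ra^\mu|h_t|\lesssim_\mu\Lambda^\mu\quad\text{for all }\mu\ge0 .
\end{equation}
This holds for $f$ by \eqref{eq:mom}. Since $\|h\|_*^2\le\|h\|_\infty\|\int|h|\,\ud v\|_p$, the bound \eqref{eq:dens} gives $\E\sup_t\|h_t\|_*^2\lesssim\Lambda^d$. By the definition of $\tau$, the error in \eqref{eq:Lyap} then obeys
\begin{equation}\label{eq:err}
\E\int\Theta_t\|h_t\|_*^2\,\ud t\lesssim\Lambda^{d-B}.
\end{equation}

\smallskip
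\textit{Step 1: decay of the functional.}
Since $|\hat f|\le1$, we have $\cN(f)\lesssim l^2\cD(f)+l^{-d}$ for $l\ge1$. Thus \eqref{eq:Lyap} with $R=1$ implies
\[
\ud\cN_1(f)\le\big(-cl^{-2}\cN_1(f)+Cl^{-d-2}+C\Theta_t\|f\|_*^2\big)\ud t+\ud\mathcal M .
\]
Take $l=\Lambda^{1/2}/\log\Lambda$, multiply by $e^{ct/l^2}$, and use \eqref{eq:max} and \eqref{eq:err} on $[\Lambda/4,\Lambda/2]$. This gives $\E\cN(f_{\Lambda/2})\lesssim\Lambda^{-d/2}(\log\Lambda)^d$. Next, \eqref{eq:Lyap} with $R_1=\Lambda^{1/2+1/(4d)}$ yields
\begin{equation}\label{eq:diss}
\E\int_{\Lambda/2}^{2\Lambda}\big(\cD(f)+R_1^{1-d}\|\tilde\rho_{R_1}[f]\|_2^2\big)\ud t\lesssim\Lambda^{-d/2}(\log\Lambda)^d .
\end{equation}

\smallskip
\textit{Step 2: the field is small at most times.}
Note that $\nu\le1/(4d)$. By \eqref{eq:diss} and \eqref{eq:energy}, outside an event of probability $\lesssim\Lambda^{-\nu}(\log\Lambda)^d$,
\begin{equation}\label{eq:step2}
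\int_{\Lambda/2}^{2\Lambda}\|\tilde\rho_{R_1}[f]\|_2^2\,\ud t\le\Lambda^{-1/4},\qquad\sup_{t\le2\Lambda}\int|v|^2f_t\le\Lambda^{1+\nu}.
\end{equation}
On this event the mass in $\{|v|\ge R_1\}$ is at most $\Lambda^{-1/(4d)}$. Moreover, $\|\tilde\rho_{R_1}[f]\|_2\le\Lambda^{-1/(4d)}$ except on a set of times of measure at most one. At all other times,
\[
\|E\|_1\lesssim\|\rho_f-1\|_1\lesssim\Lambda^{-1/(4d)}.
\]
Interpolation with $\|E\|_{C^{1/2}}\le1$ gives $\|E\|_{C^{1/4}}\lesssim\|E\|_1^{1/(4d+2)}$, and $4d(4d+2)<20d^2$. Hence, for large $\Lambda$,
\begin{equation}\label{eq:badtimes}
|\mathcal B|\le1,\qquad\text{where }\ \mathcal B=\{t\in[\Lambda/2,2\Lambda]:\ t<\tau,\ \|E(t)\|_{C^{1/4}}>\Lambda^{-\alpha}\}.
\end{equation}

\smallskip
\textit{Step 3: the slow modes follow the heat equation.}
The difference $\mathfrak e=\Pi f-G$ vanishes at time $\Lambda/2$ and satisfies
\[
\ud\mathfrak e=\big(\Delta_v\mathfrak e-\dv_v\Pi(Ef)\big)\ud t-\sum_k\dv_v\Pi(\sigma_kf)\,\ud\beta_k .
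\]
Only $\tilde f$ enters the source terms, because $E$ and the $\sigma_k$ have mean zero. The Cauchy--Schwarz inequality in $\xi$ and the rapid decay of $\hat\varphi$ give
\[
\|\Pi(Ef)\|_2^2+L^2\|\dv_v\Pi(Ef)\|_2^2\lesssim\|E\|_{H^s}^2\cD(f)\lesssim\|E\|_{C^{1/4}}^2\cD(f).
\]
Lemma \ref{lem:weight} implies $\pi_n(\ell)w(0,\eta)\le P^nw(\ell,\eta)\le w(\ell,\eta)$. Therefore, by \eqref{eq:jump},
\[
\sum_k\|\dv_v\Pi(\sigma_kf)\|_2^2\lesssim L^{-2}\cD(f).
\]
Apply It\^o's formula to $\|\mathfrak e\|_2^2$. For $t\notin\mathcal B$, integrate the field term by parts and absorb $\nabla\mathfrak e$ into the dissipation. For $t\in\mathcal B$, use the bound on $\dv_v\Pi(Ef)$ instead. In both cases,
\[
\ud\|\mathfrak e\|_2^2\le\big(\mathbf 1_{\mathcal B}\|\mathfrak e\|_2^2+C\Lambda^{-2\alpha}\cD(f)\big)\ud t+\ud\mathcal M .
\]
Multiply by the adapted factor $\exp(-|\mathcal B\cap[0,t]|)$, and use \eqref{eq:max}, \eqref{eq:diss} and \eqref{eq:badtimes}. After discarding a further event of probability $\lesssim\Lambda^{-\alpha}(\log\Lambda)^d$, we have $\sup_t\|\mathfrak e\|_2^2\lesssim\Lambda^{-d/2-\alpha}$.

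Both $G_t$ and $\Pi f_t$ are probability densities, and $\int|v|^2G_t\lesssim\Lambda^{1+\nu}$ by \eqref{eq:step2}. Splitting at $|v|=\Lambda^{1/2+\nu}$, we find
\[
\|\mathfrak e\|_1=2\int(G_t-\Pi f_t)_+\lesssim\Lambda^{d/4+d\nu/2}\Lambda^{-d/4-\alpha/2}+\Lambda^{-\nu}\lesssim\Lambda^{-\nu}.
\]
This proves \eqref{eq:slow}.

\smallskip
\textit{Step 4: repeated removal of the slow modes.}
Fix an integer $t_0\in[\Lambda,2\Lambda)$. Let $m=\lceil B/\delta\rceil$, which depends only on $d$, and let $r_0=t_0-mT\ge3\Lambda/4$. Starting from $h^{-1}=f$, define for $0\le j\le m$
\[
g_j=\Pi h^{j-1}_{r_j},\qquad h^j_t=S_{r_j,t}\big(h^{j-1}_{r_j}-g_j\big),
\]
where the non-random times $r_{j+1}\in[r_j,r_j+T]$ are chosen below. Then $r_m\le t_0$, and
\begin{equation}\label{eq:split}
f_t=\sum_{i=0}^jS_{r_i,t}g_i+h_t^j,\qquad t\ge r_j .
\end{equation}
By induction and \eqref{eq:mom}, each $h^j$ is a transported function satisfying \eqref{eq:tame}.

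Put $N_j=\E\cN(h^j_{r_j})$, so that $N_0\lesssim1$. By \eqref{eq:Lyap} and \eqref{eq:err}, there is a time $r_{j+1}\in[r_j,r_j+T]$ with $\E\cD(h^j_{r_{j+1}})\lesssim T^{-1}(N_j+\Lambda^{d-B})$. Then \eqref{eq:gap} gives
\[
N_{j+1}\lesssim\Lambda^{-\delta}(N_j+\Lambda^{d-B}),\qquad\text{and hence}\qquad N_m\lesssim\Lambda^{d-B}.
\]
From now on let $R=\Lambda^2$. Apply \eqref{eq:Lyap} to $h^m$, together with \eqref{eq:max}, \eqref{eq:err} and \eqref{eq:trace}. Outside an event of probability $\lesssim\Lambda^{-2}$,
\begin{equation}\label{eq:remainder}
\sup_{t_0\le t\le t_0+1}\|\rho_R[h^m_t]\|_{H^{-1}}^2+\int_{t_0}^{t_0+1}\|\tilde\rho_R[h^m_t]\|_2^2\,\ud t\lesssim\Lambda^{-B'}.
\end{equation}

\smallskip
\textit{Step 5: the removed part has nearly constant density.}
Let $\mathcal O_j$ be the set of points $(x,v)\in\X$ such that, on the characteristic starting from $(x,v)$ at time $r_j$, the martingale part of the velocity exceeds $\frac12(\Xi+(|v|-3R)_+)$ in modulus before time $(t_0+1)\wedge\tau$. We have $\Xi^2/T=\Lambda^{3\delta}$. The exponential martingale inequality and Fubini's theorem give
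\[
\E|\mathcal O_j|\lesssim\int\exp\Big(-\frac{c(\Xi+(|v|-3R)_+)^2}T\Big)\ud v\lesssim e^{-\Lambda^\delta}.
\]
Outside an event of probability $\lesssim\Lambda^{-2}$, the sets $\mathcal Z_t=\bigcup_{r_j\le t}\Phi_{r_j,t}(\mathcal O_j)$ therefore have measure at most $\Lambda^{-B}$.

By \eqref{eq:badtimes}, $\int_{r_0}^{t_0+1}\|E\|_\infty\ud t\le(mT+1)\Lambda^{-\alpha}+1\le\Xi/2$. So a characteristic starting at $(x,v)\notin\mathcal O_j$ changes its velocity by at most $\Xi+\frac12(|v|-3R)_+$. If it reaches $\{|v|\le2R\}$, then it started in $\{|v|\le3R\}$ and its velocity has changed by at most $\Xi$.

For a function $b$ of $v$ alone, write $b^*(v)=\sup_{|v'-v|\le\Xi}|b(v')|$, and put $G=G_{r_0}$. We have shown that, for $r_j\le t\le t_0+1$ and $t<\tau$,
\begin{equation}\label{eq:point}
|S_{r_j,t}b|\le b^*,\qquad|S_{r_0,t}G-G|\le\Xi(\nabla G)^*\qquad\text{on }\{|v|\le2R\}\setminus\mathcal Z_t .
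\end{equation}
The function $G$ is bounded, and it results from running the heat flow on a probability density for a time of at least $\Lambda/4$. Hence
\[
\|(\nabla G)^*\|_1\lesssim\Lambda^{-1/2},\qquad\|\Pi G-G\|_1\lesssim L\Lambda^{-1/2},\qquad\|G_{r_j}-G\|_1\lesssim T/\Lambda .
\]
Since $G$ and $S_{r_0,t}G$ have the same mass, \eqref{eq:point} also gives
\[
\|S_{r_0,t}G-G\|_1=2\int(G-S_{r_0,t}G)_+\lesssim\Xi\Lambda^{-1/2}+\Lambda^{-B}+R^{-2}\Lambda^{1+\nu}\lesssim\Lambda^{-\nu}.
\]

Set $b_0=g_0-G$ and $b_j=g_j$ for $j\ge1$. By \eqref{eq:slow}, $\|b_0\|_1\lesssim\Lambda^{-\nu}$. For $j\ge1$, identity \eqref{eq:split} yields
\[
b_j=(\Pi f_{r_j}-G)+(G-\Pi G)+\Pi(G-S_{r_0,r_j}G)-\sum_{i<j}\Pi S_{r_i,r_j}b_i .
\]
So $\|b_j\|_1\lesssim\Lambda^{-\nu}$ for all $j\le m$, by induction. Each $b_j$ is the mollification at scale $L$ of a function with $L^1$ norm $\lesssim1$, whence $L^{2d}\|\nabla^{2d}b_j\|_1\lesssim1$. Use $W^{d,1}\subset L^\infty$ on cubes of side $L$, and interpolate the derivatives in $L^1$. This gives
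\begin{equation}\label{eq:star}
\|b_j^*\|_1\lesssim(\Xi/L)^d\sum_{i=0}^dL^i\|\nabla^ib_j\|_1\lesssim\Lambda^{2d\delta}\Lambda^{-\nu/2}=\Lambda^{-\nu/4}.
\end{equation}

For $t\in[t_0,t_0+1]$, let
\[
F_t=\sum_{j=0}^mS_{r_j,t}g_j-G=\sum_{j=0}^mS_{r_j,t}b_j+(S_{r_0,t}G-G).
\]
By \eqref{eq:point} and \eqref{eq:star}, together with $\|F_t\|_\infty\lesssim1$,
\begin{equation}\label{eq:good}
\|\rho_R[F_t\mathbf 1_{\mathcal Z_t^c}]\|_\infty\lesssim\Lambda^{-\nu/4},\qquad\|\rho_R[F_t\mathbf 1_{\mathcal Z_t}]\|_2^2\lesssim R^d|\mathcal Z_t|\le\Lambda^{2d-B}.
\end{equation}

\smallskip
\textit{Step 6: improvement of both thresholds.}
By \eqref{eq:mom} and \eqref{eq:dens} with $\mu=B+2$, outside an event of probability $\lesssim\Lambda^{-2}$,
\begin{equation}\label{eq:tail}
\sup_{t\le2\Lambda}\|\rho_f\|_p\le\Lambda^d,\qquad\sup_{t\le2\Lambda}\|\rho_f-\rho_R[f]\|_2^2\le\Lambda^{d-B}.
\end{equation}
We have $f=G+F+h^m$, and $G$ generates no field. Thus $E=E_1+E_2$ on $[t_0,t_0+1]$, where
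\[
E_1=\mathsf E\big[\rho_R[F\mathbf 1_{\mathcal Z^c}]\big],\qquad E_2=\mathsf E\big[\rho_R[F\mathbf 1_{\mathcal Z}]+\rho_R[h^m]+\rho_f-\rho_R[f]\big].
\]
The Calder\'on--Zygmund estimate and \eqref{eq:good} give $\|E_1\|_{W^{1,q}}\lesssim_q\Lambda^{-\nu/4}$ for all $1<q<\infty$. By \eqref{eq:remainder}, \eqref{eq:good} and \eqref{eq:tail},
\[
\sup_t\|E_2\|_2^2+\int_{t_0}^{t_0+1}\|\nabla E_2\|_2^2\,\ud t\lesssim\Lambda^{-B'},\qquad\sup_t\|E_2\|_{W^{1,p}}\lesssim\Lambda^d .
\]
Now \eqref{eq:trace} and \eqref{eq:B} imply
\[
\|E\|_{C^{1/2}}\lesssim\Lambda^{-\nu/4}+\Lambda^{d-\vartheta B'/2}\lesssim\Lambda^{-\nu/4}.
\]
Lemma \ref{lem:excess} with $q=4(B+3)/\nu$, together with \eqref{eq:B}, gives
\[
\int_{t_0}^{t_0+1}\Theta_t\,\ud t\lesssim\Lambda^{-q\nu/4}+\Lambda^{-(1+a/2)B'}\lesssim\Lambda^{-B-3}.
\]
There are $\Lambda$ choices of $t_0$, so \eqref{eq:improve} follows for large $\Lambda$. The discarded events have total probability $\lesssim\Lambda^{-\nu}(\log\Lambda)^d+\Lambda^{-1}$, which is at most $\Lambda^{-\nu/2}$ for large $\Lambda$.
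\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{S4.3}
With $C_d=c_d^{-3/2}$, the condition on $\kappa$ gives \eqref{eq:scaled} after rescaling. Choose a power of two $\Lambda_0$ above the threshold of Proposition \ref{prop:block} such that, with sums over $\Lambda=2^i\Lambda_0$, $i\ge0$,
\[
\Lambda_0^{-\nu/5}\le\frac\theta2,\qquad\sum_\Lambda\Lambda^{-\nu/2}\le\frac\varepsilon2,\qquad\sum_\Lambda(3\Lambda)^B\Lambda^{-B-1}\le\frac14 .
\]
This choice does not depend on $n$. Next choose $n_0$ so that the event of Proposition \ref{prop:init} has probability at least $1-\varepsilon/2$ for all odd $n\ge n_0$.

With probability at least $1-\varepsilon$, that event occurs and the conclusions of Proposition \ref{prop:block} hold for all these $\Lambda$. Then $\tau>\Lambda_0$, $\|E\|_{C^{1/2}}\le\theta/2$ on $[\Lambda_0,\tau)$, and $\int_0^\tau(1+t)^B\Theta_t\,\ud t\le3/4$. Neither threshold can be attained, so $\tau=T_*=\infty$. This proves (i), and \eqref{eq:improve} gives (ii) with $\gamma=\nu/5$.

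For (iii), observe that $\hat\varphi(L\eta)\ge1/2$ when $|\eta|\le1/(2L)$. For such $\eta$, \eqref{eq:slow} implies
\[
\big|\hat f_t(0,\eta)-e^{-(t-\Lambda/2)|\eta|^2}\hat f_{\Lambda/2}(0,\eta)\big|\lesssim\Lambda^{-\nu},\qquad\Lambda/2\le t\le2\Lambda .
\]
Fix $y\in\R^d$ and a dyadic $\Lambda_1\ge\Lambda_0$. For large $t$, the frequency $\eta=y/\sqrt{2t}$ is admissible for every $\Lambda\le2t$. Chaining the estimates from $\Lambda_1$ to $t$ gives
\[
\big|\hat f_t(0,\eta)-e^{-(t-\Lambda_1)|\eta|^2}\hat f_{\Lambda_1}(0,\eta)\big|\lesssim\Lambda_1^{-\nu}.
\]
Letting $t\to\infty$ and then $\Lambda_1\to\infty$, we obtain $\hat f_t(0,y/\sqrt{2t})\to e^{-|y|^2/2}$. L\'evy's continuity theorem and the scaling of section \ref{S2} complete the proof.\qed

\begin{remark}
(1) The fields \eqref{eq:noise} belong to the class considered in \cite{CSZZ25}, but they are not gradients. Gradient noise as in \cite{FL25} would require a different weight, and we do not treat it. We also make no claim for weak noise or for probability one, and the exponent $\gamma$ is not optimized.

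(2) Property (iii) identifies the long-time size of a computational velocity domain. On the event of the theorem, a ball of radius $r\sqrt{2\kappa t}$ asymptotically contains the same fraction of the mass as $B(0,r)$ does for the standard Gaussian.
\end{remark}

\section{An example of collapse without noise}\label{S5}

The virial proof of blow-up \cite{Hor82} is set in the whole space, so we give a periodic example. It places a pseudo-conformal collapse of the type studied in \cite{LMR07} inside a compensated spherical cavity, as in the Einstein--Straus model \cite{ES45}.

\begin{proposition}\label{prop:blow}
Let $d\ge4$ and $\lambda<0$. There is a probability density $f_0\in C_c^\infty(\X)$ for which the solution of \eqref{eq:Vla}--\eqref{eq:Poi} with $\sigma_k\equiv0$ satisfies $\|E(t)\|_\infty\to\infty$ in finite time.
\end{proposition}

\begin{proof}
By scaling, assume $\lambda=-1$, so that $\dv E=1-\rho_f$. It suffices to treat $d=4$, since a solution may be multiplied by a smooth, compactly supported probability density in $(v_5,\dots,v_d)$. In this proof, spatial integrals use Lebesgue measure on $[-\pi,\pi]^4$ or $\R^4$.

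\textit{A steady state on $\R^4$.}
The function $f_*=\Psi(U(x)-|v|^2/2)$ is a steady state with field $E_*=\nabla U$ whenever
\[
-\Delta U=\int\Psi(U-|v|^2/2)\,\ud v .
\]
For $\Psi=\mathbf 1_{(0,\infty)}$ this is the Lane--Emden equation $-\Delta U=2\pi^2U_+^2$. Its exponent is subcritical in $\R^4$, so the radial solution with $U(0)=1$ decreases and becomes negative. By continuous dependence, the same holds for a smooth $\Psi$ with values in $[0,1]$ that vanishes on $(-\infty,0]$ and equals one on $[\epsilon,\infty)$, if $\epsilon$ is small. This gives a nonzero, radial steady state $0\le f_*\in C_c^\infty(\R^8)$. Replacing it by $\mu^{-1}f_*(x,v/\sqrt\mu)$, we can prescribe its mass.

\textit{The outer matter.}
Let $0\le\phi\le1$ be smooth and radial, equal to one for $|x|\le1/2$ and to zero for $|x|\ge1$. Let $\psi$ be a smooth radial probability density supported in $|v|\le1$. Take a smooth radial $\varrho_c$ supported in $|x|\le1/8$ with $\int\varrho_c=\int\phi$. Solve the Vlasov equation for $F$ on $\T^4$, with initial value $(1-\phi(x))\psi(v)$ and field $\mathsf E[\rho_F+\varrho_c]$. The iteration of Lemma \ref{lem:local}, started from the zero field, converges on some $[0,t_1]$ with $t_1\le1/8$, and all iterates are supported in $|v|\le2$.

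Suppose that the field of one iterate is radial and vanishes for $|x|\ge1+2t$. The next iterate then equals $\psi(v)$ for $|x|\ge1+2t$, vanishes for $|x|\le1/2-2t$, and is invariant under simultaneous rotations of $x$ and $v$. By conservation of mass and Newton's theorem, its field is again radial and vanishes for $|x|\ge1+2t$. These properties pass to the limit. In particular $F=0$ for $|x|\le1/4$, and there the field is $x/4$ plus the Newtonian field of $\varrho_c$.

\textit{The collapsing core.}
Give $f_*$ the mass $\int\phi$, and put
\[
b(t)=b_0\sinh\frac{t_1-t}2,\qquad f_c(t,x,v)=f_*\big(x/b,\ bv-\dot bx\big),
\]
with $b_0>0$ so small that $f_c$ is supported in $|x|\le1/8$. Its density is $b^{-4}\rho_{f_*}(x/b)$, and its Newtonian field is $b^{-3}E_*(x/b)$. By Newton's theorem, replacing $\varrho_c$ by this density does not change the field acting on $F$.

Inside the cavity the total field is $x/4+b^{-3}E_*(x/b)$. Since $\ddot b=b/4$, the variables $y=x/b$ and $y'=bv-\dot bx$ satisfy
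\[
\dot y=b^{-2}y',\qquad\dot y'=b^{-2}E_*(y)
\]
along characteristics. So $f_c$ is constant along them, and $f=F+f_c$ is a smooth solution on $[0,t_1)$ with mean density one. Its field has size $b(t)^{-3}\to\infty$ as $t\to t_1$.
\end{proof}

Every such $f_0$ satisfies Hypothesis \ref{hyp} for some $M$. Theorem \ref{thm:main} therefore has the following consequence.

\begin{corollary}
Let $d\ge4$, $\lambda<0$ and $\varepsilon\in(0,1)$. There are a smooth, compactly supported initial density and finitely many trigonometric vector fields $\sigma_k$ such that the deterministic solution blows up in finite time, while the solution of \eqref{eq:Vla}--\eqref{eq:Poi} is globally smooth, with $\|E(t)\|_\infty\to0$, with probability at least $1-\varepsilon$.
\end{corollary}

\end{document}
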